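\documentclass[english]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\sE{{\mathcal E}}
\newcommand\sF{{\mathcal F}}
\newcommand\sG{{\mathcal G}}
\newcommand\sI{{\mathcal I}}
\newcommand\sL{{\mathcal L}}
\newcommand\sO{{\mathcal O}}
\newcommand\bC{{\mathbb C}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bP{{\mathbb P}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Varieties with sufficiently nef tangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

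Since Miyaoka's work [Mi87] on non-uniruled manifolds, the positivity of a vector bundle $E$ on a projective $n$-fold $X$ is often tested on curves
$$ C = D_1 \cap \ldots \cap D_{n-1}, \qquad D_i \in \vert m_iH_i \vert, $$
where $h = (H_1,\ldots,H_{n-1})$ is a collection of ample line bundles. We call such a curve an {\it $h$-curve} if it is irreducible and reduced. The bundle $E$ is {\it generically nef} if $E \vert C$ is nef for large $m_i$ and general $D_i$.

General curves miss any given set of codimension two. Peternell [Pe08] therefore introduced a second notion: $E$ is {\it sufficiently nef} if every point of $X$ is a base point of a covering family of curves on whose general member $E$ is nef. He proposed the following.

\begin{conjecture}\label{conj}
Let $X$ be a projective manifold.
\begin{enumerate}
\item Nefness of $-K_X$ implies generic nefness of $T_X$.
\item Nefness of $-K_X$ implies sufficient nefness of $T_X$.
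\item Rational connectedness of $X$ implies generic ampleness of $T_X$.
\end{enumerate}
\end{conjecture}

The main theorem of [Pe08] gives (1) and (2) for $-K_X$ semi-ample, and (3) for $-K_X$ big and nef. Part (1) was then proved by Ou [Ou23], after Cao [Ca13] and Guenancia [Gu16] had treated the case $H_1 = \ldots = H_{n-1}$. Ou also proved (3) for $-K_X$ nef. Some assumption is needed there: the total space of a general pencil of plane quartics has ample classes $H$ with $K_X \cdot H > 0$. For part (2), the best results we know of in the literature are the cases where $-K_X$ is hermitian semi-positive or $n \leq 3$ [Pe08, 4.13, 7.11, 8.2].

In this paper we prove (2), by showing that

\vskip .2cm \noindent
{\it if $-K_X$ is nef, then $T_X$ is nef on every smooth complete intersection curve of large degree.}

\vskip .2cm \noindent
In fact both $X$ and the curve may be singular. Put $m = \min m_i$ and $M = \prod m_i$, and let $\delta(C)$ be the amount by which the geometric genus of $C$ falls short of the genus of a smooth complete intersection of the same type. We say that $C$ is {\it $\epsilon$-smooth} if
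$$ m \geq 1/\epsilon \qquad \text{and} \qquad \delta(C) \leq \epsilon\, mM. $$
For equal degrees $m_i$, this allows the singularities to absorb a fixed proportion of the genus.

\begin{theorem}\label{A}
Let $(X,\Delta)$ be a projective klt pair with $-(K_X+\Delta)$ nef, and fix $h$. Then there is $\epsilon > 0$ such that $T_X \vert C$ is nef for every $\epsilon$-smooth $h$-curve $C$. If $X$ is smooth and rationally connected, $T_X \vert C$ is ample.
\end{theorem}

For curves through singular points of $X$, the meaning of $T_X \vert C$ is explained in (\ref{restr}).

\begin{corollary}\label{cor}
Part (2) of Conjecture \ref{conj} holds. More generally, if $(X,\Delta)$ is as in (\ref{A}), then $T_X$ is nef on the general $h$-curve of large degree through any given finite subset of $X$.
\end{corollary}

Both statements fail for log canonical pairs (\ref{ex1}), and the order of magnitude $mM$ in the bound for $\delta(C)$ is optimal in every dimension (\ref{ex2}).

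One next wants to know how large the degrees must be. The effective restriction theorems of Flenner [Fl84] and of Bogomolov and Langer [La04] concern (semi-)stable sheaves, and their bounds involve the degree of $X$ or the discriminant of the sheaf. In our situation there is a bound of Fujita type.

\begin{theorem}\label{B}
There is a computable number $c = c(n)$, depending only on $n$, with the following property. Let $X$ be a projective manifold of dimension $n$ with $-K_X$ nef, and let $h$ be arbitrary. Then $T_X$ is nef on the $h$-curve $C$ in each of the following cases.
\begin{enumerate}
\item $C$ is general among the $h$-curves through an arbitrary given set of $\sigma \geq 1$ points, and $m \geq c\sigma$.
\item $C$ is $\epsilon$-smooth for $\epsilon = 1/(c\, H_1^2 \cdot H_2 \cdots H_{n-1})$.
\item $X$ has Picard number one and $C$ is $(1/c)$-smooth.
\end{enumerate}
If $X$ is rationally connected, then $T_X \vert C$ is ample in all three cases.
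\end{theorem}

Thus parts (1) and (2) of the conjecture hold with degrees $m_i$ bounded in terms of the dimension alone. When $K_X \equiv 0$, the conclusion says that $T_X \vert C$ is semi-stable.

The method also clarifies the relation between the two nefness notions. The first part of the next result strengthens [Pe08, 1.1].

\begin{theorem}\label{C}
Let $E$ be a vector bundle on a projective manifold.
\begin{enumerate}
\item If $E$ is generically ample w.r.t.\ $h$, then for some $\epsilon > 0$ it is ample on all $\epsilon$-smooth $h$-curves.
\item $E$ is both generically nef and sufficiently nef if and only if for every $h$ there is $\epsilon > 0$ such that $E$ is nef on all $\epsilon$-smooth $h$-curves.
\end{enumerate}
\end{theorem}

Finally we determine all manifolds for which the conclusion of (\ref{conj})(2) holds. This sharpens [Pe08, 1.2], which says that their Albanese maps are submersions.

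\begin{theorem}\label{D}
The tangent bundle of a projective manifold $X$ is sufficiently nef if and only if there is a smooth morphism $X \to Y$ with rationally connected fibers onto a projective manifold $Y$ with $K_Y \equiv 0$.
\end{theorem}

The proofs of (\ref{A}), (\ref{B}) and (\ref{C}) start in the same way. A negative quotient of a bundle on $C$ gives a map of small degree from $C$ to a projective space, and we extend this map to $X$. For smooth divisors such extension results go back to Serrano [Se87]. The use of Bogomolov's inequality for this purpose is due to Reider, Lazarsfeld and Paoletti, see [Lz97], [Pa95], [HLU20]. Section 3 proves the version we need, which allows singularities and controls the degree.

To exclude the resulting twisted differential forms we use the theorem of Campana and P\u aun [CP19] and the structure theorem of Cao and H\"oring [CH19], in the klt version of Matsumura and Wang [MW21]. In particular we do not obtain a new proof of the smoothness of the Albanese map, which was Peternell's motivation and is now a theorem of Cao [Ca19]. For (\ref{B})(1) we need in addition an estimate for the zeroes of a twisted form which is linear in the degree of the twist. We do not know whether a bound depending only on $n$ works for {\it all} smooth $h$-curves when the Picard number is larger than one; see (\ref{quest}).

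\section{Basic definitions}

We work over $\bC$. Unless otherwise stated, $X$ is a normal projective variety of dimension $n \geq 2$, and $\tilde\Omega^p_X$ is its sheaf of reflexive $p$-forms. Boundaries have rational coefficients. Reflexive sheaves of rank one are identified with Weil divisor classes and often written additively.

\begin{notation}
A {\it polarization} is a collection $h = (H_1,\ldots,H_{n-1})$ of ample line bundles. For a Weil divisor $N$ we have the integer $N \cdot h = N \cdot H_1 \cdots H_{n-1}$. We put
$$ v = \min \{ H \cdot h \mid H \text{ an ample line bundle on } X\} \geq 1. $$
Given positive integers $m_i$, we write $L_i = m_iH_i$, $m = \min m_i$ and $M = \prod m_i$.
\end{notation}

\begin{definition}
An {\it $h$-curve} is an integral curve $C$ which is the scheme-theoretic intersection of divisors $D_i \in \vert L_i \vert$. We denote its generic point by $\eta$ and its normalization by $\nu : \tilde C \to X$. We put $N \cdot C = M\,(N \cdot h)$ and
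$$ 2\delta(C) = \Big(K_X + \sum L_i\Big) \cdot C - \big(2g(\tilde C) - 2\big), \qquad s(C) = \min_i\, L_i \cdot C \ \geq\ mMv. $$
The curve is {\it $\epsilon$-smooth} if $m \geq 1/\epsilon$ and $\delta(C) \leq \epsilon mM$.
\end{definition}

If $C$ lies in the regular locus of $X$, then $\delta(C)$ is the usual $\delta$-invariant. A smooth $h$-curve always lies there and has $\delta(C) = 0$.

\begin{definition}[{[Pe08]}]
A vector bundle is {\it generically nef (ample) w.r.t.\ $h$} if it is nef (ample) on the general $h$-curve with $m_i \gg 0$. It is {\it generically nef} if this holds for all $h$. It is {\it sufficiently nef} if for every $x \in X$ there is a family of generically irreducible curves through $x$ which covers $X$ and on whose general member the bundle is nef.
\end{definition}

\begin{notation}\label{restr}
For a coherent sheaf $\sG$ let $\sG_C$ be the vector bundle $\nu^*\sG/\text{torsion}$ on $\tilde C$. We say that $T_X \vert C$ is nef (ample) if the dual of $(\tilde\Omega^1_X)_C$ is nef (ample). For curves in the regular locus this is the usual notion.
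\end{notation}

\begin{lemma}\label{wedge}
Let $\sG$ be locally free at $\eta$. If $(\sG_C)^*$ is not nef (resp.\ not ample), then for some $p \geq 1$ the bundle $((\bigwedge^p\sG)^{**})_C$ has an invertible subsheaf of positive (resp.\ non-negative) degree.
\end{lemma}

\begin{proof}
By [Ha71], $\sG_C$ has a non-zero subbundle of positive (resp.\ non-negative) degree. Let $p$ be its rank, and map its determinant by the generic isomorphism $\bigwedge^p(\sG_C) \to ((\bigwedge^p\sG)^{**})_C$.
\end{proof}

\begin{lemma}\label{points}
Let $X$ be Cohen--Macaulay, $\Sigma \subset X$ finite and $\epsilon > 0$. For $m \gg 0$, general divisors $D_i \in \vert L_i \vert$ through $\Sigma$ cut out an $\epsilon$-smooth $h$-curve. These curves form a covering family.
\end{lemma}

\begin{proof}
Let $\pi : X' \to X$ be a resolution with $\sI_\Sigma \sO_{X'} = \sO(-E)$. For $m \gg 0$ the divisors $D_i' = \pi^*D_i - E$ move in free linear systems defining birational maps. By Bertini's theorem they cut out a smooth irreducible curve, which moves in a covering family. It is the normalization of $C = \bigcap D_i$, and $C$ is reduced, being Cohen--Macaulay and generically reduced. Since $E \cdot \pi^*L_i \equiv 0$, adjunction gives
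$$ -2\delta(C) = (K_{X'} - (n-1)E) \cdot (-E)^{n-1}, $$
which does not depend on the $m_i$.
\end{proof}

\section{Maps of small degree}

In this section $C = D_1 \cap \ldots \cap D_{n-1}$ is an $h$-curve, $s = s(C)$ and $\delta = \delta(C)$. Let $Y_0 = X$ and $Y_k = D_1 \cap \ldots \cap D_k$, and let $X_k$ be the normalization of $(Y_k)_{\rm red}$.

\begin{lemma}\label{flag}
\begin{enumerate}
\item Each $Y_k$ is irreducible and smooth at $\eta$. The pull-back of $D_k$ to $X_{k-1}$ is a prime divisor with normalization $X_k$.
\item If an effective Weil divisor $N$ contains $C$, then $N \cdot C \geq s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The equations of the $D_i$ generate the maximal ideal of the $(n-1)$-dimensional ring $\sO_{X,\eta}$. So they form a regular system of parameters, and $Y_k$ is smooth at $\eta$. By ampleness, every component of $Y_k$ meets $D_{k+1} \cap \ldots \cap D_{n-1}$ in positive dimension, and hence contains $\eta$. So there is only one component. The second assertion follows, since $X_{k-1} \to Y_{k-1}$ is finite and an isomorphism near $\eta$.

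(2) We show by descending induction on $k \leq n-2$ that a subvariety $W \subset Y_k$ of codimension one containing $C$ satisfies $W \cdot L_{k+1} \cdots L_{n-1} \geq s$. If $W = Y_{k+1}$, which is automatic for $k = n-2$, this number is $L_{k+1} \cdot C$. Otherwise $W \cdot D_{k+1}$ is an effective cycle of codimension one in $Y_{k+1}$ with a component containing $C$, and induction applies.
\end{proof}

On a normal projective variety of dimension $d$ with $d-1$ given ample classes, the {\it degree} of a rational map to $\bP_r$ is the degree of the corresponding linear system without fixed components. A rational function is regarded as a map to $\bP_1$, so its degree is that of its polar divisor. We have $\deg(F+G) \leq \deg F + \deg G$, and the degree of $(1:F_1:\ldots:F_r)$ is the largest degree of a linear combination of the $F_i$.

\begin{proposition}\label{step}
Let $Y$ be a normal projective variety of dimension $d \geq 2$. Let $D$ be a prime ample Cartier divisor with normalization $D^\nu$, and let $\Theta$ be a product of $d-2$ ample classes. Compute degrees on $Y$ with $D \cdot \Theta$ and on $D^\nu$ with $\Theta$. Put
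$$ w = D^2 \cdot \Theta, \qquad \gamma = (K_Y + D) \cdot D \cdot \Theta - K_{D^\nu} \cdot \Theta. $$
\begin{enumerate}
\item $\gamma \geq 0$.
\item If $\Phi : Y \dasharrow \bP_r$ has degree $t$, then
$\deg (\Phi \vert D^\nu) \geq t\,(1 - \sqrt{2\gamma/w} - t/w)$.
\item If $\phi : D^\nu \dasharrow \bP_r$ has degree $e$ and $3(2e+\gamma) < w$, then $\phi$ is the restriction of a map $\Phi : Y \dasharrow \bP_r$ of degree at most $2e + \gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
The statement is homogeneous in $\Theta$, so we may assume that the factors of $\Theta$ are very ample.

Take a resolution $Y_1 \to Y$ on which the strict transform $D_1$ of $D$ is smooth. The pair $(Y_1,\frac12 D_1)$ is terminal. By [BCHM10, 1.2] it has a $\bQ$-factorial minimal model $\pi : (Y',\frac12 D') \to Y$. As $D_1$ is not contracted, this pair is again terminal. So $Y'$ is smooth in codimension two, $D'$ is smooth in codimension one, and $K_{Y'} + \frac12 D'$ is $\pi$-nef.

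Let $S \subset Y'$ be cut out by the pull-backs of general members of the factors of $\Theta$. It avoids any given subset of codimension three. Thus $S$ is a smooth connected surface, and $\Gamma = S \cap D'$ is a smooth connected curve, isomorphic to the corresponding general complete intersection in $D^\nu$. From now on, products of two divisors are computed on $S$. Write $\Lambda = \pi^*D = D' + B$. The divisor $B \vert S$ is effective and contracted by $\pi$, so
$$ \Lambda \cdot B = 0, \qquad \Lambda^2 = \Lambda \cdot D' = w, \qquad \beta := -B^2 = B \cdot D' \geq 0, \qquad D'^2 = w - \beta. $$

(1) Computing the genus of $\Gamma$ in $S$ and in $D^\nu$ gives $K_{D^\nu} \cdot \Theta = (K_{Y'} + D') \cdot D'$. Hence
$$ \gamma = K_{Y'} \cdot B + \beta = (K_{Y'} + \tfrac12 D') \cdot B + \tfrac12 \beta \ \geq\ \tfrac12 \beta \ \geq\ 0. \eqno (*) $$

(2) Let $N$ be the class of the linear system without fixed components which defines $\Phi$ on $Y'$, so that $N \cdot \Lambda = t$. On a general $S$ its base scheme is finite, of length at most $N^2$. Since $\Gamma$ is smooth,
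$$ \deg(\Phi \vert D^\nu) \geq N \cdot D' - N^2 = t - N \cdot B - N^2. $$
The intersection form is negative semi-definite on $\Lambda^\perp$, which contains $B$ and $N_0 = N - (t/w)\Lambda$. As $N^2 \geq 0$, we get $N^2 \leq t^2/w$ and $-N_0^2 \leq t^2/w$. Therefore $N \cdot B = N_0 \cdot B \leq t\sqrt{\beta/w}$, and the claim follows from $(*)$.

(3) We replace $Y'$ by a resolution which is an isomorphism over its regular locus. This does not change $S$.

First let $f$ be a rational function on $D^\nu$ of degree $e' \leq e$. Consider the reflexive sheaf
$$ \sE = \{ (a,b) \in \sO_{Y'}^{\oplus 2} \mid a = fb \text{ on } D' \}. $$
Near a general $S$ it is the kernel of a surjection from $\sO^{\oplus 2}$ onto the line bundle $f^*\sO(1)$ on $D'$. So it is locally free there, $c_1(\sE) = -D'$ and $c_2(\sE \vert S) = e'$. By $(*)$,
$$ (c_1^2 - 4c_2)(\sE \vert S) = w - \beta - 4e' \ \geq\ u := w - 2\gamma - 4e \ >\ 0. $$
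Bogomolov's inequality $(c_1^2 - 4c_2) \cdot A_2 \cdots A_{d-1} \leq 0$ holds for rank two sheaves which are semi-stable w.r.t.\ nef classes $(A_1,\ldots,A_{d-1})$ with non-zero product [La04, 3.2]. So $\sE$ is not semi-stable w.r.t.\ $\Lambda \cdot \pi^*\Theta$, and there is a saturated invertible subsheaf $\sO(-N) \subset \sE$ such that $\xi = D' - 2N$ satisfies $\xi \cdot \Lambda > 0$.

On a general $S$ the corresponding section of $\sE(N)$ has isolated zeroes. Hence $e' - N \cdot D' + N^2 \geq 0$, which gives $\xi^2 \geq u$. By the Hodge index theorem $\xi \cdot \Lambda \geq \sqrt{wu} \geq u$, that is,
$$ N \cdot \Lambda \leq 2e + \gamma. $$
The inclusion $\sO(-N) \subset \sE$ is given by sections $a,b$ of $N$, not both zero, with $a = fb$ on $D'$. No non-zero section of $N$ vanishes on $D'$, because $N \cdot \Lambda < w = D' \cdot \Lambda$. So $b \vert D' \neq 0$, and $F = a/b$ is an extension of $f$ of degree at most $2e+\gamma$.

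A non-zero rational function which vanishes along $D$ has degree at least $w > 3(2e+\gamma)$. Therefore $F$ is unique, and $f \mapsto F$ is linear on any vector space of functions of degree at most $e$. We may write $\phi = (1:f_1:\ldots:f_r)$. Then all linear combinations of the extensions $F_i$ have degree at most $2e+\gamma$, and we take $\Phi = (1:F_1:\ldots:F_r)$.
\end{proof}

\begin{theorem}\label{ext}
Let $\phi : \tilde C \to \bP_r$ have degree at most $e$, and assume
$$ \theta := 8n \Big( \frac{e}{s} + \sqrt{\frac{\delta}{s}} \Big) \leq 1. $$
Then $\phi$ extends to a map $\Phi : X \dasharrow \bP_r$ which is regular at $\eta$ and whose degree w.r.t.\ $L_1 \cdots L_{n-1}$ is at most $(1+\theta)e$.
\end{theorem}

\begin{proof}
We apply (\ref{step}) to $Y = X_{k-1}$, $D^\nu = X_k$ and $\Theta = L_{k+1} \cdots L_{n-1}$, and call the invariants $w_k$ and $\gamma_k$. Then $w_k = L_k \cdot C \geq s$. Put
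$$ \kappa_k = (K_{X_k} + L_{k+1} + \ldots + L_{n-1}) \cdot L_{k+1} \cdots L_{n-1}. $$
We have $\gamma_k = \kappa_{k-1} - \kappa_k$, so $\sum \gamma_k = 2\delta$ and $0 \leq \gamma_k \leq 2\delta$.

Let $\tau = \theta/2n \leq 1/4$. Then
$$ 2\sqrt{\delta/s} + (4e+2\delta)/s \leq \tau \qquad \text{and} \qquad (1-\tau)^{-(n-1)} \leq (1-\theta/2)^{-1} \leq 1+\theta \leq 2. $$
Suppose $\phi$ has been extended to $X_k$ with degree $t_k \leq e(1-\tau)^{-(n-1-k)}$. Then $2t_k + \gamma_k \leq 4e + 2\delta < s/3$. By (\ref{step})(3) the map extends to $X_{k-1}$ with degree $t_{k-1} \leq 4e+2\delta$. Now (\ref{step})(2) improves this to $(1-\tau)t_{k-1} \leq t_k$.

By induction we arrive at a map $\Phi$ on $X$ of degree at most $(1+\theta)e < s$. By (\ref{flag})(2) no member of its linear system contains $C$. So $\Phi$ is regular at $\eta$, and its restriction to $C$ is $\phi$.
\end{proof}

\section{Restriction to curves}

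We now extend subsheaves from $C$ to $X$. Let $\sG$ be reflexive and locally free at $\eta$. A saturated subsheaf $\sL \subset \sG$ of rank one {\it extends} the invertible subsheaf $\ell \subset \sG_C$ if it is a subbundle at $\eta$ and has the same fiber there as $\ell$.

\begin{proposition}\label{sheaf}
Let $A$ and $A'$ be line bundles and let
$$ 0 \to \sG \to A^{\oplus i} \to A'^{\,\oplus j} $$
be exact. Let $C$ be an $h$-curve such that $\sG$ is a subbundle of $A^{\oplus i}$ at $\eta$. Assume
$$ \theta := 8n \Big( \frac{A \cdot C}{s(C)} + \sqrt{\frac{\delta(C)}{s(C)}} \Big) \leq 1 \qquad \text{and} \qquad (A + A') \cdot C < s(C). $$
Then every invertible $\ell \subset \sG_C$ with $\deg \ell \geq 0$ extends to some $\sL \subset \sG$ with
$$ \sL \cdot h \geq -\theta\, A \cdot h. $$
\end{proposition}

\begin{proof}
The inclusion $\ell \subset \nu^*A^{\oplus i}$ defines a map $\tilde C \to \bP_{i-1}$ of degree at most $A \cdot C$. Its extension (\ref{ext}) corresponds to a saturated subsheaf $\sL = A(-N) \subset A^{\oplus i}$ with $N \cdot C \leq (1+\theta) A \cdot C$. This is the asserted inequality. Moreover $\sL$ is a subbundle at $\eta$, with the same fiber as $\ell$.

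The components of $\sL \to A'^{\,\oplus j}$ are sections of $A' - \sL$ which vanish along $C$. Since $(A' - \sL) \cdot C \leq (A' + A) \cdot C < s(C)$, they are zero by (\ref{flag})(2). Hence $\sL \subset \sG$.
\end{proof}

\begin{corollary}\label{zero}
Let $\sG$ be a reflexive sheaf and $h$ a polarization. There is $\epsilon > 0$ such that for every $\epsilon$-smooth $h$-curve $C$, the sheaf $\sG$ is locally free at $\eta$, and every invertible $\ell \subset \sG_C$ with $\deg \ell \geq 0$ extends to some $\sL \subset \sG$ with $\sL \cdot h \geq 0$.
\end{corollary}

\begin{proof}
Dualizing a presentation of $\sG^*$ gives a sequence as in (\ref{sheaf}), with $A$ and $A'$ ample, in which $\sG$ is a subbundle outside a fixed divisor. For $m \gg 0$ this divisor does not contain $C$, by (\ref{flag})(2). Since $s(C) \geq mM$, we have $\theta \leq 8n(\epsilon\, A \cdot h + \sqrt{\epsilon})$. So for small $\epsilon$ the assumptions of (\ref{sheaf}) hold and $\theta\, A \cdot h < 1$. Now use that $\sL \cdot h$ is an integer.
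\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Choose $\epsilon$ as in (\ref{zero}) for all the bundles $\bigwedge^p E^*$, and let $C$ be $\epsilon$-smooth.

(1) If $E \vert C$ is not ample, then (\ref{wedge}) and (\ref{zero}) give $\sL \subset \bigwedge^p E^*$ with $\sL \cdot h \geq 0$. This is impossible, since $E$ is ample on a general $h$-curve.

(2) The ``if'' part follows from (\ref{points}). Conversely, let $E$ be generically nef and sufficiently nef, and suppose that $E \vert C$ is not nef. We obtain a line bundle $\sL \subset \bigwedge^p E^*$ with $\sL \cdot h \geq 0$ which extends some $\ell$ of positive degree.

By generic nefness $\sL \cdot h' \leq 0$ for all polarizations $h'$. A multilinear form which is non-positive on a product of open cones and vanishes at one point of it is zero. Thus $\sL \cdot H^{n-1} = \sL^2 \cdot H^{n-2} = 0$ for $H$ ample, and $\sL \equiv 0$ by the Hodge index theorem.

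As $\deg \ell > 0$, the map $\sL \to \bigwedge^p E^*$ must vanish at some point $x \in C$. On the normalized general member of any covering family through $x$, the saturation of $\sL$ in $\bigwedge^p E^*$ then has positive degree. This contradicts sufficient nefness.
\end{proof}

\section{Nefness properties of the tangent sheaf}

In view of (\ref{zero}) we have to understand the rank one subsheaves of $\tilde\Omega^p_X$ of non-negative degree. We begin with a variant of the main inequality of [Ou23]. Like that inequality, it rests on [CP19].

\begin{lemma}\label{CP}
Let $Z$ be a projective manifold of dimension $n$, and let $B$ be a simple normal crossing divisor with coefficients in $[0,1]$. Let $R$ be an effective $\bQ$-divisor such that $R - K_Z - B$ is nef. If $\sL \subset (\Omega^1_Z)^{\otimes q}$ is invertible, then $qn^{q-1}R - \sL$ is pseudo-effective.
\end{lemma}

\begin{proof}
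Let $A$ be ample and $t > 0$ rational. Adding a general ample $\bQ$-divisor to $B$, we get a simple normal crossing boundary $B'$ with $K_Z + B' \sim_{\bQ} R + tA$. On an adapted cover $\kappa : Z' \to Z$, the orbifold cotangent bundle $\Omega'$ of $(Z,B')$ has rank $n$, contains $\kappa^*\Omega^1_Z$, and has $c_1(\Omega') = \kappa^*(R+tA)$.

Since $K_Z + B'$ is pseudo-effective, [CP19, 1.3] says that every quotient of $\Omega'^{\otimes q}$ has non-negative degree on $\kappa^*\alpha$, for every movable class $\alpha$ on $Z$. We apply this to the quotient by the saturation of $\kappa^*\sL$ and obtain
$$ \big( qn^{q-1}(R+tA) - \sL \big) \cdot \alpha \geq 0. $$
Let $t \to 0$ and use the duality between the movable and the pseudo-effective cone [BDPP13].
\end{proof}

We shall use the following structure theorem [MW21, 1.1].

\vskip .2cm \noindent
{\it If $(X,\Delta)$ is a projective klt pair with $-(K_X+\Delta)$ nef, then some finite quasi-\'etale cover of $X$ is a locally constant fibration with rationally connected fiber $F$ over a projective klt variety $Y$ with $K_Y \equiv 0$.}

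\vskip .2cm \noindent
Here locally constant means: of the form $(Y^{\rm univ} \times F)/\pi_1(Y)$, for a diagonal action.

\begin{proposition}\label{split}
Let $(X,\Delta)$ be a projective klt pair with $-(K_X+\Delta)$ nef. Let $p \geq 1$ and let $\sL \subset \tilde\Omega^p_X$ be a saturated subsheaf of rank one with $\sL \cdot h \geq 0$. Then $\sL$ is $\bQ$-Cartier, numerically trivial, and a direct summand of $\tilde\Omega^p_X$. If $X$ is smooth and rationally connected, there is no such $\sL$.
\end{proposition}

\begin{proof}
{\bf (I)} Take a log resolution $\pi : Z \to X$ and write $K_Z + B = \pi^*(K_X+\Delta) + R$, where $B$ is a boundary and $R$ is effective and exceptional. Let $\sL_Z \subset \Omega^p_Z$ be the saturated subsheaf induced by $\sL$. By (\ref{CP}) the class $pn^{p-1}R - \sL_Z$ contains a closed positive current $T$. Its intersection number with $\pi^*H_1 \cdots \pi^*H_{n-1}$ is $-\sL \cdot h \leq 0$.

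We now argue as in [Pe08, 3.1]. The $\pi^*H_i$ are represented by semi-positive forms which are positive outside the exceptional locus. So $T$ is supported on the exceptional locus, and is therefore an exceptional divisor. It follows that $\sL_Z$ is numerically equivalent to an exceptional divisor, which can be taken with rational coefficients. Since $X$ has rational singularities, ${\rm Pic}^0(Z) = \pi^*{\rm Pic}^0(X)$, and this group is divisible. Hence $k\sL \sim kP$ for some $k > 0$ and some $P \in {\rm Pic}^0(X)$.

If $X$ is smooth and rationally connected, it is simply connected. Then $\sL$ is trivial, which contradicts $H^0(X,\Omega^p_X) = 0$.

{\bf (II)} It remains to construct a retraction $\tilde\Omega^p_X \to \sL$, and it is enough to do so over the regular locus. We may pass to a finite quasi-\'etale cover: such a cover is \'etale over the regular locus, and the normalized trace of a retraction is a retraction. Taking the cyclic cover defined by $\sL - P$, we may assume $\sL = P$. After a further cover we have a locally constant fibration $f : X \to Y$ as above.

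The fiber $F$ underlies a klt pair and is rationally connected. So ${\rm Pic}^0(F) = 0$, and $H^0(F,\tilde\Omega^i_F) = 0$ for $i > 0$ by [GKKP11, 5.1]. In particular $P = f^*P_Y$ for a numerically trivial line bundle $P_Y$. By local constancy we have, on the regular locus,
$$ \Omega^p_X = \bigoplus_i f^*\Omega^{p-i}_Y \otimes \Omega^i_{X/Y}. $$
Restricting to the fibers, we see that the inclusion of $P$ has no component with $i > 0$, and that it is the pull-back of an inclusion $P_Y \subset \tilde\Omega^p_Y$.

By [GGK19, 8.1] the sheaf $\tilde\Omega^p_Y$ is a direct sum of stable sheaves of slope zero. The projection of $P_Y$ to one of them is non-zero, hence an isomorphism. This gives a retraction $\tilde\Omega^p_Y \to P_Y$, and $\Omega^p_X \to f^*\Omega^p_Y \to P$ is the retraction we want.
\end{proof}

\begin{corollary}\label{noext}
In the situation of (\ref{split}), suppose that $\sL$ extends $\ell \subset (\tilde\Omega^p_X)_C$ for some $h$-curve $C$. Then $\deg \ell \leq 0$.
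\end{corollary}

\begin{proof}
The retraction induces a map $\ell \to \sL_C$ which is non-zero at $\eta$. If $k\sL$ is Cartier, then $(\sL_C)^{\otimes k}$ embeds into $\nu^*(k\sL)$, which has degree zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A} and Corollary \ref{cor}]
Choose $\epsilon$ as in (\ref{zero}) for all the sheaves $\tilde\Omega^p_X$, and let $C$ be $\epsilon$-smooth. If $T_X \vert C$ is not nef, then by (\ref{wedge}) some $(\tilde\Omega^p_X)_C$ contains an $\ell$ of positive degree. It extends to $\sL$ with $\sL \cdot h \geq 0$, contradicting (\ref{noext}). If $T_X \vert C$ is not ample, we still obtain $\sL$, so that $X$ cannot be smooth and rationally connected. The corollary follows from (\ref{points}), since $X$ is Cohen--Macaulay.
\end{proof}

\section{Uniform bounds}

In this section $X$ is a projective manifold with $-K_X$ nef, and $\sG = \Omega^p_X$ for some $1 \leq p \leq n$. Let $r \leq 2^n$ be the rank of $\sG$. All constants implied by $O(\cdot)$ depend only on $n$ and can be read off from the proofs.

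\begin{lemma}\label{const}
There are positive integers $a$ and $b$, depending only on $n$, such that for every ample line bundle $H$:
\begin{enumerate}
\item $jH$ is very ample for $j \geq b$, and $K_X + bH$ is nef;
\item $\sG$ is a subbundle of a direct sum of copies of $aH$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b_0 = \binom{n+1}{2} + 1$. By [AS95], $K_X + b_0H + P$ is spanned for every nef line bundle $P$. In particular $jH$ and $jH - K_X$ are spanned for $j \geq b_0$. Since $b_0H$ is ample and spanned, $K_X + (n+2)b_0H + P$ is very ample [Lz04, 1.8.23]. So $b = (n+2)b_0$ satisfies (1).

Now $\Omega^1_X(2bH)$ is spanned, and for $a = 2nb$ so is
$$ \sG^*(aH) = \textstyle\bigwedge^{n-p}\big(\Omega^1_X(2bH)\big) \otimes \sO_X(2pbH - K_X). $$
Dualizing gives (2).
\end{proof}

\begin{lemma}\label{small}
There is $\epsilon_0 > 0$, depending only on $n$, with the following property. If $\epsilon \leq \epsilon_0$ and $C$ is an $\epsilon$-smooth $h$-curve, then every invertible $\ell \subset \sG_C$ with $\deg \ell \geq 0$ extends to some $\sO(-N) \subset \sG$ with
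$$ N \cdot h \leq 8na\,(a\epsilon v + \sqrt{\epsilon v}) < v. $$
\end{lemma}

\begin{proof}
Choose $H$ ample with $H \cdot h = v$, and embed $\sG$ as a subbundle of $A^{\oplus i}$, where $A = aH$. Then $\sG$ is the kernel of the exterior product with $\det \sG$, which is a map from $A^{\oplus i}$ to a sum of copies of $A' = (r+1)A - \det \sG$. By (\ref{const})(1) we have $(A+A') \cdot C = O(Mv)$. Since $s(C) \geq mMv$, Proposition \ref{sheaf} applies for small $\epsilon_0$, with $\theta \leq 8n(a\epsilon + \sqrt{\epsilon/v})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}, cases (2) and (3)]
Let $\ell$ and $N$ be as in (\ref{small}). In case (2) we have $\epsilon v \leq 1/c$, so $N \cdot h < 1$ if $c$ is large. In case (3), $N$ is not ample, because $N \cdot h < v$. In both cases $N \cdot h \leq 0$, and we conclude by (\ref{wedge}), (\ref{split}) and (\ref{noext}) as before.
\end{proof}

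In case (1) we must also deal with the range $1 \leq N \cdot h < v$. The subsheaf $\sO(-N)$ depends on $C$, so generality of $C$ does not keep the curve away from its zeroes. We shall compare it with a flag of subsheaves which is fixed in advance, in the manner of Minkowski's successive minima.

\begin{notation}\label{minima}
By (\ref{CP}) with $B = R = 0$, the $h$-degrees of invertible subsheaves of $\sG$ are non-positive integers. Put $\sF_0 = 0$. For $1 \leq j \leq r$ choose $\sL_j$ of maximal $h$-degree among the invertible subsheaves of $\sG$ not contained in $\sF_{j-1}$, and let $\sF_j$ be the saturation of $\sF_{j-1} + \sL_j$. Write $\det \sF_j = \sO(-N_j)$. The inclusion $\sF_j \subset \sG$ gives a section
$$ \omega_j \in H^0\big(X, \textstyle\bigwedge^j \sG \otimes \sO(N_j)\big) $$
without zeroes in codimension one. We put $N_0 = 0$ and $\omega_0 = 1$. These data depend only on $X$, $h$ and $p$.
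\end{notation}

\begin{lemma}\label{Nj}
\begin{enumerate}
\item $N_j$ is pseudo-effective.
\item For every $k$ we have $-N_j^2 \cdot \prod_{i \neq k} L_i \leq ja\,(N_j \cdot h)\,M/m$.
\item At every point $x \in X$, the section $\omega_j$ vanishes to order $O(1 + N_j \cdot h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from (\ref{CP}), as $\bigwedge^j \sG$ is a direct summand of $(\Omega^1_X)^{\otimes q}$ for $q = pj$.

(2) By (\ref{const})(2) the components of $\omega_j$ are sections of $N_j + jaH_k$ without common divisorial zeroes. A linear system without fixed components meets every effective divisor in an effective cycle. By (1) and passage to the limit,
$$ N_j \cdot (N_j + jaH_k) \cdot \prod_{i \neq k} L_i \geq 0. $$

(3) Let $\mu$ be the order, and let $\pi : Z \to X$ be the blow-up of $x$, with exceptional divisor $E$. Then $\omega_j$ gives an inclusion $\sO(\mu E - \pi^*N_j) \subset (\Omega^1_Z)^{\otimes q}$. We apply (\ref{CP}) with $B = 0$ and $R = (n-1)E$, for which $R - K_Z = -\pi^*K_X$ is nef. It shows that $\pi^*N_j - (\mu - \mu_0)E$ is pseudo-effective, where $\mu_0 = (n-1)qn^{q-1}$. Intersecting with the nef classes $b\pi^*H_i - E$ gives $\mu \leq \mu_0 + b^{n-1} N_j \cdot h$.
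\end{proof}

For a section $\alpha$ of a vector bundle which does not vanish identically on the smooth curve $C$, let $z(\alpha)$ be the number of zeroes of $\alpha \vert C$, counted with multiplicities.

\begin{proposition}\label{loss}
Let $C$ be a smooth $h$-curve with $m > \max(b,r)$ on which no $\omega_j$ vanishes identically. Let $\omega \in H^0(X,\sG(N))$ have no zeroes in codimension one, with $\omega \vert C \neq 0$. Assume that $d = N \cdot h$ satisfies $1 \leq d \leq v$. Then there is an index $j$ with $N_j \cdot h \leq rd$ such that
$$ z(\omega) \leq z(\omega_j) + O(Md/m). $$
\end{proposition}

\begin{proof}
{\bf (I)} Let $j$ be minimal such that the image of $\omega : \sO(-N) \to \sG$ lies in $\sF_j$. By the choice of the $\sL_i$ we have $\sL_i \cdot h \geq -d$ for $i \leq j$. Hence
$$ 0 \leq N_i \cdot h \leq id \qquad (i \leq j). $$
Since $\omega_j$ has no divisorial zeroes, we can write
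$$ \omega \wedge \omega_{j-1} = \psi\, \omega_j $$
with a non-zero section $\psi$ of $G = N + N_{j-1} - N_j$. We have $G \cdot C \leq rMd < s(C)$, so $\psi \vert C \neq 0$ by (\ref{flag})(2). At each point of $C$ the order of $\omega$ is at most the sum of the orders of $\psi$ and $\omega_j$. Therefore
$$ z(\omega) \leq z(\alpha) + z(\omega_j), \qquad \text{where } \alpha = (\omega,\psi) \in H^0\big(X,\sG(N) \oplus \sO(G)\big). $$
It remains to show that $z(\alpha) = O(Md/m)$.

{\bf (II)} The complete intersection $Y_k = D_1 \cap \ldots \cap D_k$ is smooth along $C$. Its singular locus misses $D_{k+1} \cap \ldots \cap D_{n-1}$, and so has codimension at least two. Thus $Y_k$ is normal. Let $z_k$ be the degree w.r.t.\ $L_{k+1} \cdots L_{n-1}$ of the divisorial part of the zero scheme of $\alpha \vert Y_k$. Then $z_0 = 0$ and $z_{n-1} = z(\alpha)$. So it suffices to prove $z_k - z_{k-1} \leq O(Md/m)$.

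Cut $Y_{k-1}$ by general members of $\vert L_{k+1} \vert, \ldots, \vert L_{n-1} \vert$. We get a normal surface on which $D_k$ cuts out a smooth curve $\Gamma$, so the surface is smooth along $\Gamma$. Let $S$ be its minimal resolution. We compute on $S$ from now on. Let $W$ be the divisorial part of the zero scheme of $\alpha$ on $S$. Then $W \cdot \Gamma = z_{k-1}$, while $\alpha$ has $z_k$ zeroes on $\Gamma$.

Put $N' = N - W$ and $G' = G - W$. Dividing by an equation of $W$, we obtain sections $\omega'$ of $\sG(N')$ and $\psi'$ of $G'$ whose common zero scheme is finite, of length at least $z_k - z_{k-1}$. Embed $\sG$ as a subbundle of a sum of copies of $aH_k$. A general linear combination of the components of $\omega'$ is a section of $N' + aH_k$ which vanishes on no component of the divisor of $\psi'$. Hence
$$ z_k - z_{k-1} \leq aH_k \cdot G' + N' \cdot G'. $$

{\bf (III)} The divisors $W$ and $G'$ are effective and $\Gamma$ is nef. So $W \cdot \Gamma$ and $G' \cdot \Gamma$ lie between $0$ and $G \cdot \Gamma \leq rMd$. In particular
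$$ H_k \cdot G' = \Gamma \cdot G'/m_k \leq rMd/m. $$
Since $G' - N' = N_{j-1} - N_j$, we have
$$ 4\,N' \cdot G' = (N'+G')^2 + (N_{j-1}+N_j)^2 - 2N_{j-1}^2 - 2N_j^2. $$
The last two terms contribute at most $O(Md/m)$, by (\ref{Nj})(2). The classes $N'+G'$ and $N_{j-1}+N_j$ have degree of absolute value $O(Md)$ on $\Gamma$, and
$$ \Gamma^2 = L_k \cdot C \geq mMv \geq mMd. $$
By the Hodge index theorem their squares are at most $O(Md/m)$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}, case (1)]
Let $\Sigma$ be the given set and $m \geq c\sigma$, with $c$ large in terms of $n$. By (\ref{const}), $\sI_\Sigma(\sigma bH_i)$ is spanned and $(m_i - \sigma b)H_i$ is very ample. So the divisors in $\vert L_i \vert$ through $\Sigma$ form a very ample system on the blow-up of $\Sigma$. The general complete intersection $C$ through $\Sigma$ is therefore a smooth $h$-curve, has a general tangent direction at each point of $\Sigma$, and meets the zero sets of the $\omega_j$, for all $p$ and $j$, only in $\Sigma$. By (\ref{Nj})(3),
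$$ z(\omega_j) = O\big(\sigma(1 + N_j \cdot h)\big). $$

Let $\ell \subset \sG \vert C$ be invertible of degree $\geq 0$. By (\ref{small}) it extends to $\omega : \sO(-N) \to \sG$ with $d = N \cdot h < v$. Suppose that $d \geq 1$. Since $\ell$ lies in the saturation of $\sO(-N) \vert C$, Proposition \ref{loss} gives
$$ 0 \leq \deg \ell \leq z(\omega) - Md \leq Md\, \big( O(1/m) + O(\sigma/M) - 1 \big). $$
As $M \geq m \geq c\sigma$, this is impossible for large $c$. Hence $d \leq 0$, and we conclude by (\ref{wedge}), (\ref{split}) and (\ref{noext}).
\end{proof}

\section{The rational quotient}

In this section $X$ is a projective manifold. Theorem \ref{D} is the combination of the next two propositions. The first follows a pattern known from [CH19] and [HIM22]: one shows that the foliation defined by the rational quotient is regular.

\begin{proposition}
If $T_X$ is sufficiently nef, then the rational quotient of $X$ can be realized as a smooth morphism $f : X \to Y$ onto a projective manifold with $K_Y \equiv 0$.
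\end{proposition}

\begin{proof}
Let $X \dasharrow W$ be the rational quotient, with $W$ smooth. We may assume $p = \dim W > 0$. By [GHS03] and [BDPP13], $K_W$ is pseudo-effective. So is the saturation $\sL \subset \Omega^p_X$ of its pull-back.

Let $x \in X$, and let $(C_t)$ be a covering family through $x$ with $T_X \vert C_t$ nef for general $t$. For general $t$ we have $\sL \cdot C_t \geq 0$, and $\sL \to \Omega^p_X$ is not identically zero on $C_t$. By nefness, $\sL \cdot C_t = 0$ and the map has no zero on $C_t$. In particular it does not vanish at $x$.

Thus $\sL$ is a subbundle, and the foliation defined by the rational quotient is regular. It has a compact rationally connected leaf. By [H\"o07, 2.11] such a foliation is the relative tangent bundle of a submersion $f : X \to Y$ with connected fibers. The manifold $Y$ is projective, as it maps injectively to the Hilbert scheme of $X$. All fibers are rationally connected [Ko96, IV.3.11], and $\sL = f^*K_Y$.

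It remains to show $\sL \equiv 0$. Let $T$ be a closed positive current in $c_1(\sL)$. For almost all $t$ the curve $C_t$ is not contained in the polar set of $T$. So the Lelong number of $T$ at $x$ is at most $\sL \cdot C_t = 0$. As all Lelong numbers vanish, $\sL$ is nef [De92]. The nef reduction of $\sL$ is an almost holomorphic map which contracts all $\sL$-trivial curves through a very general point, and $\sL$ is numerically trivial on its general fibers [BCE02, 2.1]. These curves cover $X$, so the reduction is constant and $\sL \equiv 0$.
\end{proof}

\begin{proposition}
Let $f : X \to Y$ be a smooth morphism with rationally connected fibers onto a projective manifold with $K_Y \equiv 0$. Then $T_X$ is sufficiently nef.
\end{proposition}

\begin{proof}
Fix $x \in X$. If $Y$ is a point, we take the deformations of a very free rational curve through $x$ which keep $x$ fixed [Ko96, IV.3.9]. So let $\dim Y > 0$.

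Nefness is an open condition in families of bundles on smooth curves [Sh77]. Hence the smooth connected curves through $x$ on which $T_X$ is nef form countably many algebraic families. It suffices to show that they are not all contained in a countable union $V$ of proper subvarieties.

Choose $x' \notin V$. There is a smooth connected curve $B \subset Y$ through $f(x)$ and $f(x')$ with $T_Y \vert B$ nef. This is clear if $\dim Y = 1$, and follows from (\ref{B})(1) otherwise. The manifold $X_B = f^{-1}(B)$ is not contained in $V$. Let $x''$ be a very general point of $X_B$, so that $x'' \notin V$. By [GHS03] the fibration $X_B \to B$ has a section, and by [Ko96, IV.6.10] it then has a section $C$ through $x$ and $x''$.

The sections form countably many families. By generic smoothness, the normal bundle of any section through a very general point is spanned at that point. So $T_{X/Y} \vert C$ is nef, and the sequence
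$$ 0 \to T_{X/Y} \vert C \to T_X \vert C \to T_Y \vert B \to 0 $$
shows that $T_X \vert C$ is nef.
\end{proof}

\section{Examples}

We finish by testing the assumptions of Theorem \ref{A}.

\begin{example}\label{ex1}
{\it Log canonical singularities are not enough.} Let $A$ be an elliptic curve and $X$ the blow-up of $A \times \bP_1$ at a point of $A \times \{0\}$. Let $\Delta$ be the strict transform of $A \times \{0,\infty\}$. Then $(X,\Delta)$ is log canonical and $K_X + \Delta \sim 0$. The pull-back of a non-zero $1$-form on $A$ vanishes at the node of the singular fiber of $X \to A$. So $T_X$ is not nef on any curve which passes through the node and dominates $A$.
\end{example}

\begin{example}\label{ex2}
{\it The bound for $\delta(C)$ has the right order.} Let $S \to \bP_1$ be an elliptic K3 surface with a section and $24$ nodal fibers, and let $F$ be a fiber. Let $\hat S$ be the blow-up of the nodes, with exceptional divisor $E$. We omit pull-backs from the notation. Choose $H$ ample on $S$ with $H \cdot F = 3$. Then $H - E$ is relatively ample over $\bP_1$. After adding a multiple of $F$ to $H$, it is ample.

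On $X = S \times \bP_{n-2}$ take $H_1 = nH \boxtimes \sO(1)$ and $H_i = H \boxtimes \sO(1)$ for $i > 1$. Let $m_1 = m \gg 0$. General members of $\vert m_1(H_1 - nE) \vert$ and of $\vert m_iH_i \vert$, $i > 1$, cut out a smooth curve $\tilde C \subset \hat S \times \bP_{n-2}$. It is the normalization of an $h$-curve $C \subset X$, and
$$ E \cdot \tilde C = 24nM, \qquad F \cdot \tilde C = 6(n-1)M, \qquad \delta(C) = 12n(nm-1)M < 12n^2\,mM. $$
The differential of $X \to \bP_1$ maps $\nu^*T_X$ onto a line bundle of degree $(2F - E) \cdot \tilde C < 0$. So $T_X \vert C$ is not nef, although $-K_X$ is nef.
\end{example}

\begin{example}\label{ex3}
{\it For pairs, $\epsilon$ cannot depend only on $n$.} Fix $m$ and $k > 4m$. Let $X$ be the blow-up of $\bP_1 \times \bP_1$ at $k$ points of $\bP_1 \times \{0\}$. Let $S_0$ and $S_\infty$ be the strict transforms of $\bP_1 \times \{0\}$ and $\bP_1 \times \{\infty\}$, and let $F$ be a fiber of the first projection. For $\Delta = (1 - \frac1k)S_0$ the pair $(X,\Delta)$ is klt, and
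$$ -(K_X + \Delta) = \tfrac1k S_0 + S_\infty + 2F $$
is nef.

The divisor $-K_X$ is relatively very ample over $\bP_1$. So for $t \gg 0$ the divisor $H = -K_X + tF$ is ample, and $\vert mH \vert$ contains a smooth curve $C$ through the nodes of all $k$ singular fibers. The differential of $X \to \bP_1$ maps $T_X \vert C$ onto a line bundle of degree $4m - k < 0$.
\end{example}

Without a boundary we know of no such example, and the following remains open.

\begin{question}\label{quest}
Is there a number $c(n)$ such that, on every projective $n$-fold $X$ with $-K_X$ nef, the bundle $T_X$ is nef on all smooth $h$-curves with $m \geq c(n)$?
\end{question}

By (\ref{loss}) it would suffice to prove $z(\omega_j) = O\big((N_j \cdot h)\,M/m\big)$ on all smooth $h$-curves, for those $j$ with $N_j \cdot h \leq rv$.

\end{document}
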